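\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Oh{\mathcal{O}}
\newcommand\nxt{\mathsf{next}}
\newcommand\gap{\mathsf{gap}}
\newcommand\hgt{\mathsf{height}}

\title{Finding Cycle Leaders and Inverting Permutations\\ in Optimal Time and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cycle leader algorithm reports one element from every cycle of a permutation $\pi$ of $n$ elements. It is the standard tool for rearranging an array in place. For a readonly $\pi$, Fich, Munro, and Poblete gave in 1990 an algorithm with $\Oh(n\log n)$ time and $\Oh(\log^2 n)$ bits of space, whereas the best deterministic bound for $\Oh(\log n)$ bits has been $\Oh(n^{1+\epsilon})$. Using locally consistent sampling, we obtain a deterministic algorithm with $\Oh(n\log n)$ time and $\Oh(\log n)$ bits. As a corollary, an array can be permuted within the same bounds. More generally, we find cycle leaders in $\Oh(n\log\frac{n}{S})$ time using $\Oh(S)$ bits, and we prove a matching lower bound, which holds even for randomized algorithms that can also evaluate $\pi^{-1}$. Finally, if $\pi$ is stored in a rewritable array whose cells have no spare bits, we invert it in $\Oh(n)$ time using $\Oh(\log n)$ extra bits. Here too the previous bound was $\Oh(n^{1+\epsilon})$.
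\end{abstract}

\section{Introduction}

Rearranging data according to a given permutation is one of the most basic operations on arrays. It occurs in matrix transposition, in indirect sorting of large records, and inside many space-efficient algorithms. With one mark bit per element the task is a linear-time exercise, and its complexity without mark bits has been studied since the work of Knuth~\cite{Knuth}. In this paper we consider two versions of the problem, for a readonly and for a rewritable permutation. We approach the first one through the locally consistent sampling that Kosolobov and Sivukhin~\cite{KS} used to build string indexes in small space.

In the readonly version, an algorithm can evaluate a permutation $\pi$ of $\{0,1,\ldots,n-1\}$ and must move the item at every position $v$ of a data array to position $\pi(v)$. A single cycle is easy to rotate. The difficulty is to rotate each cycle exactly once, that is, to select one \emph{leader} in every cycle. The rule analyzed by Knuth walks from each element until it returns or meets a smaller element. It uses $\Oh(\log n)$ bits and takes $\Oh(n\log n)$ time on a random permutation, but quadratic time in the worst case.

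Fich, Munro, and Poblete~\cite{FMP} achieved $\Oh(n\log n)$ worst-case time with $\Oh(\log^2 n)$ bits. They could reduce the space to $\Oh(\log n)$ bits only when $\pi^{-1}$ is also available. This left open whether $\Oh(n\log n)$ time is possible \emph{strictly in place}, with a constant number of indices and with access to $\pi$ alone. Three decades later, Dudek, Gawrychowski, and Pokorski~\cite{DGP} gave the first subquadratic deterministic algorithm of this kind. It takes $\Oh(n^{1+\epsilon})$ time, for any constant $\epsilon>0$. We are not aware of a later improvement, nor of a superlinear lower bound for general small-space algorithms.

In the rewritable version, $\pi$ is stored in an array and has to be replaced with $\pi^{-1}$. A cell can hold only numbers from $\{0,1,\ldots,n-1\}$, so that marking by signs is not allowed. El-Zein, Munro, and Robertson~\cite{EMR} solved this problem in $\Oh(n\log n)$ time with $\Oh(\log^2 n)$ extra bits. For $\Oh(\log n)$ bits, Gu\'spiel~\cite{Guspiel} obtained $\Oh(n^{3/2})$ time, and Dudek et al.~\cite{DGP} improved this to $\Oh(n^{1+\epsilon})$.

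We determine the complexity of both finding leaders and inverting. For a readonly $\pi$, we find cycle leaders, and hence permute an array, deterministically in $\Oh(n\log n)$ time using $\Oh(\log n)$ bits. With $\Oh(S)$ bits the time becomes $\Oh(n\log\frac nS)$, and we show that no algorithm finds leaders asymptotically faster. In particular, $\Omega(n\log n)$ time is necessary even with $n^{0.99}$ bits. For a rewritable $\pi$, we give a strictly in-place inversion in linear time. Table~\ref{tbl} compares these results with the best bounds known to us.

\begin{table}[ht]
\caption{Worst-case deterministic bounds; $\epsilon>0$ is a constant.}\label{tbl}
\centering
\begin{tabular}{r|c|c|c}\hline
Algorithm & \cite{FMP,EMR} & Dudek et al.~\cite{DGP} & Theorems~\ref{thm:main} and~\ref{thm:invert}\\\hline
Extra space in bits & $\Oh(\log^2 n)$ & $\Oh(\log n)$ & $\Oh(\log n)$\\\hline
Leaders, readonly $\pi$ & $\Oh(n\log n)$ & $\Oh(n^{1+\epsilon})$ & $\Oh(n\log n)$\\\hline
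Inversion, rewritable $\pi$ & $\Oh(n\log n)$ & $\Oh(n^{1+\epsilon})$ & $\Oh(n)$\\\hline
\end{tabular}
\end{table}

Our lower bound concerns leaders, so it covers the permuting algorithms that rotate one cycle at a time. We prove no lower bound for permuting by an arbitrary sequence of swaps.

\paragraph{Techniques.}
Our starting point is the construction of partitioning sets in~\cite{KS}, which develops the work of Birenzwige, Golan, and Porat~\cite{BGP}. It begins with all positions of a string and thins them out in phases. The set left after phase $k$ is \emph{locally consistent}: membership is decided by the $\Oh(2^k)$ letters around a position. It is also \emph{locally sparse}: any $2^k$ consecutive positions contain $\Oh(1)$ members. Such a set may be too large to store, but it can be generated again from the readonly input when it is needed.

We apply this idea to the cycles of $\pi$, viewed as circular strings that can be read in one direction only. Fich et al.\ also use a hierarchy of sets, but theirs is not locally consistent. Their level $k$ consists of the local minima of level $k-1$, whose elements may be arbitrarily far apart. Recognizing level $k$ thus involves all lower levels, with a pointer for each. In a locally consistent hierarchy we can instead regenerate level $k$ directly from $\pi$, and local sparsity pays for the rereading. Since the letters of a cycle are distinct and we need no upper bound on the gaps, minima in windows of radius about $2^k$ can replace the coin tossing and recompression of~\cite{KS}.

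Window minima are familiar from ring elections~\cite{HS} and from string sampling~\cite{BBG,SWA}. Testing them seems to require a walk backwards. We avoid it by passing the responsibility for an element to a process that stands behind it, as is done in~\cite{FMP} and in the unidirectional elections of~\cite{DKR,Peterson}.

The lower bound follows the method of Borodin and Cook~\cite{BC}. The hard permutation has equally many elements in cycles of each of $k=\Theta(\log\frac nS)$ lengths. A walk of length $\ell$ then closes a cycle of length $\ell$ only with probability $\Oh(1/k)$, so most of the walking is wasted.

Section~\ref{sec:anchors} defines our sets and states the main theorem with its applications. Section~\ref{sec:refine} gives the strictly in-place algorithm. Section~\ref{sec:speed} speeds it up with more space and then treats rewritable inputs. Section~\ref{sec:lower} proves the lower bound; one counting argument is deferred to Appendix~\ref{app}.

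\section{Anchor Sets with Applications}\label{sec:anchors}

We write $[i..j]$ and $[i..j)$ for integer intervals, and $\log$ is in base~2. Fix a permutation $\pi$ of $[0..n)$. We identify each cycle with the set of its elements. The algorithms run on a word RAM with $\Theta(\log n)$-bit words, and one evaluation of $\pi$ takes constant time. The space bounds exclude $\pi$, the data array, and the write-only output. To \emph{find cycle leaders} means to output exactly one element of every cycle.

For an integer $k\ge0$, an element $v$ is a \emph{$k$-anchor} if $v\le\pi^t(v)$ for all integers $t$ with $|t|<2^k$. The set $M_k$ of all $k$-anchors has the following properties:
\begin{enumerate}
\item[(a)] whether $v\in M_k$ is determined by the elements $\pi^t(v)$ with $|t|<2^k$;
\item[(b)] $M_0=[0..n)$, $M_{k+1}\subseteq M_k$, and $M_k$ contains the minimum of every cycle;
\item[(c)] if $u,v\in M_k$ are distinct and $v=\pi^t(u)$ with $t>0$, then $t\ge2^k$.
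\end{enumerate}
Properties (a) and (b) are immediate. In (c), the inequality $t<2^k$ would give both $u\le v$ and $v\le u$. Thus, (a) is local consistency and (c) is local sparsity. Unlike the partitioning sets of~\cite{KS}, anchor sets need not be dense: the cycle $0\to1\to\cdots\to n-1\to0$ has a single $1$-anchor.

For $v\in M_k$, let $\gap_k(v)$ be the least $t>0$ with $\pi^t(v)\in M_k$, and let $\nxt_k(v)=\pi^{\gap_k(v)}(v)$. For every cycle $C$, the map $\nxt_k$ permutes $M_k\cap C$ cyclically, and the gaps of the elements of $M_k\cap C$ sum to $|C|$. Let $\hgt(C)$ be the least $k$ with $|M_k\cap C|=1$. It exists because the minimum is the only $k$-anchor in $C$ when $2^k\ge|C|$.

\begin{lemma}\label{lem:gaps}
If $k\le\hgt(C)$, then $\gap_k(v)\ge2^k$ for all $v\in M_k\cap C$. Consequently, $|M_k\cap C|\le|C|/2^k$ and $\hgt(C)\le\log|C|$.
\end{lemma}
\begin{proof}
For $k<\hgt(C)$, the cycle has at least two $k$-anchors, and the bound follows from~(c). For $k=\hgt(C)$, the only gap is $|C|$. If $k=0$, there is nothing to prove. Otherwise, $C$ has at least two $(k{-}1)$-anchors, each with a gap of at least $2^{k-1}$, so $|C|\ge2^k$. The consequences follow since the gaps sum to $|C|$.
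\end{proof}

The following main theorem is proved in Sections~\ref{sec:refine} and~\ref{sec:speed}.

\begin{theorem}\label{thm:main}
For any readonly permutation of $[0..n)$ and any integer $S$ with $\log n\le S\le n/2$, one can deterministically find cycle leaders in $\Oh(n\log\frac nS)$ time using $\Oh(S)$ bits. In particular, one can find them in $\Oh(n\log n)$ time using $\Oh(1)$ words.
\end{theorem}

\paragraph{Permuting and cycle structure.}
Let $D$ be a data array. When a leader $v$ of a cycle $C$ is reported, we swap $D[v]$ with $D[\pi^t(v)]$ for $t=1,2,\ldots,|C|-1$. This moves the item at every position $u\in C$ to $\pi(u)$. The search for leaders never reads $D$, so the swaps do not disturb it. In the same way we can print $C$, or just count it.

\begin{corollary}
Within the bounds of Theorem~\ref{thm:main}, one can permute an array according to $\pi$, print $\pi$ in cycle notation, and compute the number of cycles and the sign of $\pi$.
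\end{corollary}

\section{Refinement of Anchor Sets}\label{sec:refine}

In this section we find cycle leaders with $\Oh(1)$ words. The sets $M_k$ are never stored. We first show how to get from one $k$-anchor to the next without consulting $M_1,\ldots,M_{k-1}$.

\begin{lemma}\label{lem:scan}
Given $k\le\hgt(C)$ and $v\in M_k\cap C$, one can compute $\nxt_k(v)$ and $\gap_k(v)$ in $\Oh(\gap_k(v))$ time using $\Oh(1)$ words.
\end{lemma}
\begin{proof}
Denote $m=2^k$ and $v_t=\pi^t(v)$. By Lemma~\ref{lem:gaps}, $m\le\gap_k(v)\le|C|$. For $i=1,2,\ldots$, consider the block of elements $v_t$ with $t\in[im..(i+1)m)$. Its $m$ elements are distinct, and their offsets differ by less than $m$. Hence, only the minimum of the block can be a $k$-anchor. By~(a), whether it is one depends only on elements $v_t$ with $t\in[(i-1)m..(i+2)m)$.

When processing block $i$, we keep a pointer to $v_{(i-1)m}$. One walk from this pointer finds the minimum of the block and its offset $t$. A second walk compares $v_t$ with all $v_{t'}$ such that $|t'-t|<m$. If $v_t$ is a $k$-anchor, we return $v_t$ and $t$. Otherwise, we advance the pointer by $m$ steps and go to the next block. Each block takes $\Oh(m)$ time. Since $\gap_k(v)\ge m$, the first success occurs in block $\lfloor\gap_k(v)/m\rfloor$ and gives the right answer.
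\end{proof}

For each $x=0,1,\ldots,n-1$ in turn, we run a \emph{test} that either accepts or rejects $x$. The test keeps one current element $v$, initially $v=x$, and goes through phases $k=0,1,\ldots$. At the beginning of phase $k$, the current element is a $k$-anchor.

\medskip\noindent\textbf{Refinement rule.}
\emph{In phase $k$, compute $u=\nxt_k(v)$. If $u=v$, accept $x$. Otherwise, compute $w=\nxt_k(u)$. If $w\notin M_{k+1}$, reject $x$. If $w\in M_{k+1}$, set $v=w$ and enter phase $k+1$.}
\medskip

The test examines $w$ rather than $v$ because it can reach the elements that precede $w$. Indeed, $u\ne v$ means that $k<\hgt(C)$ for the cycle $C$ of $x$. By Lemma~\ref{lem:gaps}, we then have $w=\pi^d(v)$ with
\[
d=\gap_k(v)+\gap_k(u)\ge2^{k+1}.
\]
By~(a), the membership of $w$ in $M_{k+1}$ depends only on the elements $\pi^t(v)$ with $|t-d|<2^{k+1}$. All these offsets satisfy $0<t<2d$, so one forward walk from $v$ decides it. Together with Lemma~\ref{lem:scan}, this shows that the phase takes $\Oh(\gap_k(v)+\gap_k(u))$ time. Only $x$, $v$, and $k$ are kept between phases, so a test uses $\Oh(1)$ words.

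\begin{lemma}\label{lem:tests}
Let $C$ be a cycle and $k\le\hgt(C)$. Among the tests of the elements of $C$, those that enter phase $k$ hold each element of $M_k\cap C$ exactly once as their current element. They spend $\Oh(|C|)$ time in this phase in total. Exactly one element of $C$ is accepted, and this happens in phase $\hgt(C)$.
\end{lemma}
\begin{proof}
We use induction on $k$. The first claim is trivial for $k=0$. Suppose that it holds for some $k<\hgt(C)$. Then $|M_k\cap C|\ge2$, so no test accepts in phase $k$. The map $v\mapsto\nxt_k(\nxt_k(v))$ is a bijection of $M_k\cap C$. Thus, each element of $M_k\cap C$ occurs as $w$ in exactly one test. Since $M_{k+1}\subseteq M_k$, the first claim holds for $k+1$.

For $k=\hgt(C)$, a single test remains. It finds $u=v$ and accepts. In every phase, the time is proportional to the sum of $\gap_k(v)+\gap_k(\nxt_k(v))$ over $v\in M_k\cap C$, which is $2|C|$.
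\end{proof}

We output the accepted elements. By Lemmas~\ref{lem:gaps} and~\ref{lem:tests}, they are cycle leaders, and the total time is $\Oh(\sum_C|C|(1+\log|C|))=\Oh(n\log n)$. This proves the last claim of Theorem~\ref{thm:main}.

\section{Speeding up the Refinement Procedure}\label{sec:speed}

Every phase walks around the cycles again because its results cannot be recorded. We consider two ways of recording them: in additional space, and in the input itself.

\paragraph{Additional space.}
Let $R=\lceil n/S\rceil\ge2$ and $K=\lceil2\log R\rceil$. We interrupt every test when it enters phase $K$. By Lemma~\ref{lem:tests}, one pass over all tests now takes $\Oh(nK)=\Oh(n\log\frac nS)$ time and accepts one element in each cycle of height less than $K$. The interrupted tests enumerate the set $Q$ of all $K$-anchors in the remaining cycles. By Lemma~\ref{lem:gaps}, $|Q|\le n/2^K\le n/R^2$.

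We make two passes. The first one outputs the accepted elements. It also splits $[0..n)$ into at most $S$ ranges of at most $R$ consecutive numbers and flags, in a bit array, the ranges that intersect $Q$. We equip this array with a constant-time rank structure, which takes $\Oh(S)$ bits and $\Oh(S)$ construction time~\cite{Clark}. Then we allocate $R$ mark bits for each flagged range, at most $R|Q|\le S$ bits in total. The mark of any element of $Q$ is now accessible in constant time by one rank query.

The second pass ignores accepted elements. When it produces an unmarked $v\in Q$, we output $v$ and mark all $K$-anchors of its cycle $C$ by iterating $\nxt_K$. By Lemma~\ref{lem:scan}, this takes $\Oh(|C|)$ time, and it happens exactly once for each remaining cycle. This completes the proof of Theorem~\ref{thm:main}.

\paragraph{Rewritable input.}
Suppose that $\pi$ is stored in an array $A$, with $A[v]=\pi(v)$. Now a pointer to the next surviving element can be written into $A$. It is then enough to remove one element at a time, from the largest to the smallest, and anchors are not needed.

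\begin{theorem}\label{thm:invert}
If each cell of $A$ can be overwritten with any number from $[0..n)$, then one can deterministically replace $\pi$ with $\pi^{-1}$ in $\Oh(n)$ time using $\Oh(1)$ extra words. Within the same bounds, one can find cycle leaders or permute a data array, and leave $A$ as it was.
\end{theorem}

The algorithm consists of two loops:
\begin{enumerate}
\item \textbf{for} $i=n-1,\ldots,0$: \quad \textbf{while} $A[i]>i$ \textbf{do} $A[i]\gets A[A[i]]$;
\item \textbf{for} $i=0,\ldots,n-1$: \quad $j\gets A[i]$; \ $A[i]\gets A[j]$; \ $A[j]\gets i$.
\end{enumerate}
The first loop is a search for nearest smaller values (see~\cite{BSV}) carried out along the cycles. The second is the inside-out form of the usual shuffle~\cite{Durstenfeld}, with prescribed swaps instead of random ones.

\begin{proof}
For $v\in[0..i]$, let $\pi_i(v)$ be the first element of the sequence $\pi(v),\pi^2(v),\ldots$ that is at most $i$. Then $\pi_i$ is a permutation of $[0..i]$ and $\pi_{n-1}=\pi$. Denote $c_i=\pi_i(i)$. Note that $c_i=i$ if $i$ is the minimum of its cycle, and $c_i<i$ otherwise.

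We claim that iteration $i$ of the first loop sets $A[i]=c_i$. Assume that $A[j]=c_j$ for all $j>i$. The inner loop maintains the following invariant: if $A[i]=j$, then all elements that lie strictly between $i$ and $j$ on the forward walk from $i$ exceed $\max\{i,j\}$. Initially there are no such elements. If $j>i$, then $j$ is not the minimum of its cycle. Hence, $c_j<j$, and the elements strictly between $j$ and $c_j$ exceed $j$. Replacing $j$ with $c_j$ therefore preserves the invariant. The value of $A[i]$ strictly decreases, and the inner loop stops at the first element that is at most $i$, which is $c_i$.

If the inner loop for $i$ makes a step from $j$, then, by the invariant, $i$ is the first element smaller than $j$ on the backward walk from $j$. Thus, $j$ determines $i$, and there are at most $n$ steps over all iterations.

Next, we claim that iteration $i$ of the second loop leaves $\pi_i^{-1}$ in $A[0..i]$. Earlier iterations do not touch $A[i]$, so this iteration reads $j=c_i$. If $j=i$, then $\pi_i$ is $\pi_{i-1}$ extended by a fixed point, and the claim follows. Otherwise, $\pi_i$ is obtained from $\pi_{i-1}$ by inserting $i$ immediately before $j$. Then $\pi_i^{-1}(i)=\pi_{i-1}^{-1}(j)$ and $\pi_i^{-1}(j)=i$, while the other values are unchanged. These are exactly the two assignments of the loop. In the end, $A$ stores $\pi^{-1}$.

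After the first loop, the indices with $A[i]=i$ are cycle leaders. To permute a data array $D$, we swap $D[i]$ and $D[j]$ in iteration $i$ of the second loop. By induction, after this iteration each cell $D[p]$ with $p\le i$ holds the item that was initially at position $A[p]$. So the item from position $v$ ends at $\pi(v)$. A second inversion restores $A$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We use the standard model of branching programs~\cite{BC}. Such a program is a directed acyclic graph with a source. Each inner node queries $\pi(v)$ or $\pi^{-1}(v)$, for some \emph{argument} $v$, and has one outgoing edge for each answer. Each edge carries a possibly empty list of outputs. The program has \emph{space} $S$ if it has at most $2^S$ nodes, and its \emph{time} is the length of its longest path. A randomized program is a distribution over such programs. An algorithm with $S\ge\log n$ bits of memory and at most $n^2$ queries yields a program with space $\Oh(S)$, whose nodes record the memory and the number of queries made.

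\begin{theorem}\label{thm:lower}
Let $S$ be an integer such that $k=\lfloor\frac15\log\frac{n}{S+4}\rfloor\ge2$. Any randomized branching program with space $S$ that finds cycle leaders with probability at least $\frac12$ for every permutation of $[0..n)$ has time at least $nk/160=\Omega(n\log\frac nS)$.
\end{theorem}

Thus, Theorem~\ref{thm:main} is optimal for all $S$ between $\log n$ and a small constant fraction of $n$. For the proof, denote $t=S+4$, $L=2^k$, and $h=ktL$. Since $tL^5\le n$ and $k\ge2$, we have
\begin{equation}\label{eq:params}
h\le\frac{kn}{2^{4k}}\le\min\Big\{\frac n{128},\frac{kn}{256}\Big\}
\qquad\text{and}\qquad
\frac{h^2L}{n}\le\frac{k^2t}{L^2}\le t.
\end{equation}

\paragraph{The hard distribution.}
Call the $k$ lengths $1,2,4,\ldots,2^{k-1}$ \emph{short}. Let $\mathcal F$ be the family of permutations that have $\lfloor n/(2k\ell)\rfloor$ cycles of each short length $\ell$ and one \emph{long} cycle on the remaining elements. The cycles of each short length cover at most $n/(2k)$ elements, so the long cycle has at least $n/2$ elements. All short cycles together cover at least $n/2-kL\ge n/4$ elements. We draw $\pi$ uniformly from $\mathcal F$.

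A query reveals an \emph{arc} $(u,\pi(u))$. A set $P$ of arcs splits $[0..n)$ into paths, possibly with a single element, and \emph{closed} cycles. We write $\pi\supseteq P$ if all arcs of $P$ are arcs of $\pi$. The next lemma says that the length of a cycle remains hidden until the cycle is closed. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:switch}
Let $P$ be a set of at most $n/8$ arcs of some permutation in $\mathcal F$, and let $v$ be outside the closed cycles of $P$. Conditioned on $\pi\supseteq P$, the cycle of $v$ has any given short length with probability at most $2/k$, and it is short with probability at most $2/3$.
\end{lemma}

The \emph{weight} of an output is the length of its cycle if this cycle is short, and $0$ otherwise. A correct run outputs a total weight of at least $n/4$. We show that $h$ queries yield a weight of only $\Oh(h/k)$.

\begin{lemma}\label{lem:segment}
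Run a deterministic program from a fixed node for at most $h$ queries. With probability at most $4e^{-t}$, the outputs lie in pairwise distinct cycles and have total weight at least $20tL$.
\end{lemma}
\begin{proof}
Let $P$ be the current set of arcs revealed during this run. Conditioned on the answers so far, $\pi$ is uniform subject to $\pi\supseteq P$. An element is \emph{seen} if it belongs to an arc of $P$. The argument of a query becomes a \emph{start} if it is not yet seen. Every path or cycle of $P$ that has an arc contains a start. At the end of the run, we divide the outputs into three classes.

\emph{Outputs on closed cycles with one start.}
Call a query an \emph{attempt of size $\ell$} if it asks for an arc not in $P$, and its argument lies on a path with exactly one start and exactly $\ell$ elements, where $\ell$ is short. The attempt \emph{succeeds} if it closes this path. Every closed cycle with one start was closed by an attempt. So it suffices to bound the total size $X$ of the successful attempts.

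As long as a path has only one start, all its arcs come from queries with arguments on this path. Therefore, an attempt of size $\ell$ is the $\ell$th query that adds an arc to its path. The sizes of the attempts for one start are distinct powers of two, and their sum is less than twice the number of these queries. Different starts account for different queries, so the total size of all attempts is at most $2h$.

By Lemma~\ref{lem:switch}, an attempt succeeds with conditional probability at most $2/k$. Since $e^y-1\le2y$ for $0\le y\le1$, we have
\[
1+\tfrac2k\big(e^{\ell/L}-1\big)\le e^{4\ell/(kL)}.
\]
Hence, the exponential of $\frac1L(\text{size of successful attempts so far})-\frac4{kL}(\text{size of all attempts so far})$ is a supermartingale. It follows that $\mathbb E[e^{X/L}]\le e^{8h/(kL)}=e^{8t}$. By Markov's inequality, $\Pr[X\ge9tL]\le e^{-t}$.

\emph{Outputs on closed cycles with several starts.}
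The number of such cycles is at most the number $Y$ of starts that lie in the same short cycle as an earlier start. To bound $Y$, generate $\pi$ by taking a fixed collection of cycles of the prescribed lengths and labeling their $n$ places by a uniformly random bijection. Condition on the answers so far and on the places of all seen elements. The place of a new start is then uniform among at least $n-2h$ places. At most $hL$ of them belong to short cycles with earlier starts. So each query increases $Y$ with conditional probability at most $2hL/n$. By~\eqref{eq:params},
\[
\mathbb E[e^Y]\le\big(1+4hL/n\big)^h\le e^{4h^2L/n}\le e^{4t}.
\]
Thus, $\Pr[Y\ge5t]\le e^{-t}$. If $Y<5t$, the cycles of this class have total length less than $5tL$.

\emph{Outputs outside closed cycles.}
Condition on all answers, which determine the outputs and their classes. Suppose that this class has at least $6t$ outputs, and fix two disjoint groups of $3t$ of them. If all outputs lie in distinct cycles, at most one lies in the long cycle. Then one of the two groups lies entirely in distinct short cycles.

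To bound the probability of this event for a given group, examine its elements one by one. If an element lies on a cycle that is already closed, the event fails. Otherwise, by Lemma~\ref{lem:switch}, its cycle is short with probability at most $2/3$. In that case we reveal the whole cycle, add it to $P$, and continue. The lemma remains applicable since $|P|\le h+3tL\le n/8$. The probability for the two groups together is at most $2(2/3)^{3t}\le2e^{-t}$. If the class has fewer than $6t$ outputs, its weight is less than $6tL$.

Adding up, outside an event of probability $4e^{-t}$, outputs in distinct cycles have total weight less than $9tL+5tL+6tL=20tL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $T$ be the time of the program. By averaging, we may assume that it is deterministic and correct on at least half of $\mathcal F$. The probability that the event of Lemma~\ref{lem:segment} occurs for at least one node is at most $2^S\cdot4e^{-S-4}<\frac1{10}$. So there is a permutation in $\mathcal F$ on which the program is correct and the event occurs for no node.

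Cut the run on this permutation into at most $\lceil T/h\rceil$ segments of at most $h$ queries. The outputs of each segment lie in distinct cycles, so their weight is less than $20tL=20h/k$. Since the total weight is at least $n/4$, we have $\lceil T/h\rceil\ge nk/(80h)$. By~\eqref{eq:params}, $T\ge nk/80-h\ge nk/160$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BSV} O.~Berkman, B.~Schieber, and U.~Vishkin. Optimal doubly logarithmic parallel algorithms based on finding all nearest smaller values. \emph{J. Algorithms}, 14(3), 1993.
\bibitem{BGP} O.~Birenzwige, S.~Golan, and E.~Porat. Locally consistent parsing for text indexing in small space. In \emph{SODA}, 2020.
\bibitem{BBG} N.~Bj{\o}rner, A.~Blass, and Y.~Gurevich. Content-dependent chunking for differential compression, the local maximum approach. \emph{J. Comput. Syst. Sci.}, 76, 2010.
\bibitem{BC} A.~Borodin and S.~Cook. A time-space tradeoff for sorting on a general sequential model of computation. \emph{SIAM J. Comput.}, 11(2), 1982.
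\bibitem{Clark} D.~Clark. \emph{Compact Pat Trees}. PhD thesis, University of Waterloo, 1996.
\bibitem{DKR} D.~Dolev, M.~Klawe, and M.~Rodeh. An $O(n\log n)$ unidirectional distributed algorithm for extrema finding in a circle. \emph{J. Algorithms}, 3(3), 1982.
\bibitem{DGP} B.~Dudek, P.~Gawrychowski, and K.~Pokorski. Strictly in-place algorithms for permuting and inverting permutations. In \emph{WADS}, 2021.
\bibitem{Durstenfeld} R.~Durstenfeld. Algorithm 235: Random permutation. \emph{Commun. ACM}, 7(7), 1964.
\bibitem{EMR} H.~El-Zein, J.~I. Munro, and M.~Robertson. Raising permutations to powers in place. In \emph{ISAAC}, 2016.
\bibitem{FMP} F.~E. Fich, J.~I. Munro, and P.~V. Poblete. Permuting in place. \emph{SIAM J. Comput.}, 24(2), 1995. Preliminary version in \emph{FOCS}, 1990.
\bibitem{Guspiel} G.~Gu\'spiel. An in-place, subquadratic algorithm for permutation inversion. arXiv preprint, 2019.
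\bibitem{HS} D.~S. Hirschberg and J.~B. Sinclair. Decentralized extrema-finding in circular configurations of processors. \emph{Commun. ACM}, 23(11), 1980.
\bibitem{Knuth} D.~E. Knuth. Mathematical analysis of algorithms. In \emph{IFIP Congress}, 1971.
\bibitem{KS} D.~Kosolobov and N.~Sivukhin. Construction of sparse suffix trees and LCE indexes in optimal time and space. In \emph{CPM}, 2024. arXiv:2105.03782.
\bibitem{Peterson} G.~L. Peterson. An $O(n\log n)$ unidirectional algorithm for the circular extrema problem. \emph{ACM Trans. Program. Lang. Syst.}, 4(4), 1982.
\bibitem{SWA} S.~Schleimer, D.~S. Wilkerson, and A.~Aiken. Winnowing: local algorithms for document fingerprinting. In \emph{SIGMOD}, 2003.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:switch}}\label{app}

Fix a short length $\ell$. Among the permutations $\pi\in\mathcal F$ with $\pi\supseteq P$, let $\mathcal A_\ell$ consist of those in which the cycle of $v$ has length $\ell$. Let $\mathcal B$ consist of those in which $v$ lies in the long cycle. We show that $|\mathcal A_\ell|\le\frac2k|\mathcal B|$ by exchanging the cycle of $v$ with a piece of the long cycle.

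Let $w$ be the last element of the path of $P$ that contains $v$, so that no arc of $P$ leaves $w$. Take $\pi\in\mathcal A_\ell$. Choose an element $x$ of its long cycle such that no arc of $P$ leaves either $x$ or $y=\pi^\ell(x)$. Each arc of $P$ excludes at most two choices of $x$, so there are at least $n/2-2|P|\ge n/4$ choices. The elements $x$, $y$, and $w$ are distinct. Define $\pi'$ by
\[
\pi'(x)=\pi(w),\qquad\pi'(w)=\pi(y),\qquad\pi'(y)=\pi(x),
\]
and let $\pi'$ agree with $\pi$ elsewhere. In $\pi'$, the elements $\pi(x),\ldots,\pi^\ell(x)$ form a cycle of length $\ell$, and the $\ell$ elements of the former cycle of $v$ take their place in the long cycle. No arc of $P$ has changed, so $\pi'\in\mathcal B$.

The pair $(\pi',y)$ determines $(\pi,x)$, because $x=(\pi')^{-\ell}(w)$ and the three changes can be undone. Moreover, $y$ lies in a cycle of $\pi'$ of length $\ell$, which leaves at most $n/(2k)$ possibilities for $y$ once $\pi'$ is given. Therefore,
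\[
|\mathcal A_\ell|\cdot\frac n4\le|\mathcal B|\cdot\frac n{2k},
\]
which gives the first claim. Summing over the $k$ short lengths, we obtain $\sum_\ell|\mathcal A_\ell|\le2|\mathcal B|$. Hence, the cycle of $v$ is short with probability at most $2/3$. \qed

\end{document}
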